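# A cubic law for randomization in convex optimization, and the failure of the fat-shattering conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two questions about first-order convex optimization over a general domain with a general norm.

First, oracle complexity is not bounded by any function of the fat-shattering dimension. This answers a question of Sridharan. At fixed accuracy, the complexity is instead polynomially equivalent to the sequential fat-shattering dimension.

Second, randomization can help polynomially. On an explicit polytope, at fixed accuracy, deterministic methods need $\Theta(n)$ queries and randomized methods need $\Theta(n^{1/3})$. No geometry has a larger than cubic gap.

Using Nesterov's global curvature bound, we give bounds for every modulus of smoothness. It follows that acceleration on the unit ball of a Banach space is possible exactly when the space is superreflexive. We also remove the logarithm from the Guzmán–Nemirovski lower bound on the cube.

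## 1. Problems and results

### Setting

Let $E$ be a real normed space and $K\subset E$ a convex set of diameter $D\in(0,\infty)$. A method adaptively queries points $x\in E$, receives $f(x)$ and an arbitrary subgradient, and outputs $\hat x\in K$. Its error is $f(\hat x)-\inf_Kf$, in expectation if the method is randomized.

Let $N_{\rm det}(\varepsilon)$ and $N_{\rm ran}(\varepsilon)$ be the least numbers of queries that guarantee error at most $\varepsilon$ on all convex 1-Lipschitz functions on $E$. The letters $c,C$ denote positive absolute constants.

Let $\mathcal A$ be the set of affine 1-Lipschitz functions. A *$\gamma$-shattered tree* of depth $n$ consists of points $x_\sigma\in K$, for $\sigma\in\{\pm1\}^n$, and functions $a_j\in\mathcal A$ depending only on $\sigma_1,\dots,\sigma_{j-1}$, such that
$$\sigma_j\,a_j(x_\sigma)\ge\gamma\qquad\text{for all }\sigma,j .$$
The supremum of the depths is the *sequential fat-shattering dimension* $\operatorname{sfat}(\gamma)$. Requiring the $a_j$ to be independent of $\sigma$ gives the *fat-shattering dimension* $\operatorname{fat}(\gamma)$. Both vanish for $\gamma>D/2$.

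Nesterov [1] attaches to a convex function its *global curvature bound*
$$\mu_f(t)=\sup_{\|x-y\|\le t,\ 0<\alpha<1}\frac{\alpha f(x)+(1-\alpha)f(y)-f(\alpha x+(1-\alpha)y)}{\alpha(1-\alpha)} .$$
He shows that it obeys the scaling law
$$\beta^2\omega(t)\le\omega(\beta t)\le\beta\,\omega(t)\qquad(0<\beta\le1).\tag{1}$$

Call any $\omega:(0,\infty)\to(0,\infty)$ satisfying (1) a *modulus*. Let $\mathcal F_\omega$ be the class of continuous convex $f:E\to\mathbb R$ with $\mu_f\le\omega$. The modulus $2t$ covers all 1-Lipschitz functions. The modulus $t^{1+\nu}$ describes $\nu$-Hölder gradients, up to constants.

Write $R^{\rm det}_\omega(T)$ and $R^{\rm ran}_\omega(T)$ for the minimax errors on $\mathcal F_\omega$ after $T$ queries. In the definition of $R^{\rm ran}_\omega$ only, queries are confined to $Q=\{x:\|x-o\|\le2D\}$, where $o\in K$ is fixed. All our algorithms query inside $Q$.

### Previous results

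**Which parameter governs complexity?** Srebro and Sridharan [2] bounded the complexity below by $\operatorname{fat}$. Sridharan [3, §10.1.2, Q3] asked whether $\operatorname{fat}$ also bounds it above. In September 2026, Bullins, Guzmán, Martínez-Rubio and Molina [4] gave a partial answer. They proved an upper bound in terms of $\operatorname{sfat}$, and showed that the two dimensions agree up to logarithms in the $\ell_p/\ell_q$ settings. Their lower bounds for optimization use $\operatorname{fat}$.

**Does randomization help?** For the standard geometries, Nemirovski and Yudin [5] showed that it saves at most a logarithmic factor. Braun, Guzmán and Pokutta [6] removed that factor for $\ell_p$ balls, and noted that it is open for which families the two complexities agree. They also agree up to logarithms in the $\ell_1/\ell_2$ setting [7]. Gaps are known for other problems, such as finite sums [8]. To my knowledge, neither a polynomial gap nor a general bound on the gap was known for the present problem.

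**Smooth functions on the cube.** On the unit ball of $\ell_\infty^d$, with $\nu$-Hölder gradients, the Frank–Wolfe method has error $O(T^{-\nu})$. Guzmán and Nemirovski [9] proved the lower bound $\Omega((T\ln d)^{-\nu})$ for $T\le d$.

### New results

Take the rooted tree of depth $n$ in which each internal node has $5^n+1$ children. Let $E$ be the space of real functions on the non-root nodes, with the sup norm. Let $P_n$ be the convex hull of the indicators of root-to-leaf paths, that is, the polytope of unit flows. Its diameter is 1.

**Theorem 1 (separation).** For $K=P_n$:

(a) For $\gamma\le1/2$, we have $\operatorname{fat}(\gamma)\le16/\gamma^2$ and $n\le\operatorname{sfat}(\gamma)\le n/\gamma^2$.

(b) For $\varepsilon\le1/20$,
$$n\le N_{\rm det}(\varepsilon)\le 4n/\varepsilon^2+1,\qquad c\,n^{1/3}\le N_{\rm ran}(\varepsilon)\le C\,n^{1/3}\varepsilon^{-10/3}.$$

(c) For every modulus, $R^{\rm det}_\omega(T)\ge cT\omega(1/T)$ when $1\le T<n$. For every $r\in(0,1]$, a randomized method has error at most $101\,\omega(r)$ on $\mathcal F_\omega$ after at most $4n^{1/3}r^{-10/3}$ queries.

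Parts (a) and (b) answer Sridharan's question negatively, even for randomized methods. Part (c), at accuracy $cn^{-\nu}$, also gives a polynomial gap for $\nu$-Hölder gradients when $0<\nu<1/4$.

**Theorem 2 (every geometry).** Let $0<\varepsilon<D/2$ and $\rho=D/\varepsilon$. Then
$$N_{\rm det}(\varepsilon)\le C\rho^2\ln\rho\cdot\operatorname{sfat}(\varepsilon/16),$$
$$\operatorname{sfat}(8\varepsilon)\le C\ln\rho\cdot N_{\rm det}(\varepsilon)^2,\qquad \operatorname{sfat}(8\varepsilon)\le C\rho^2\,N_{\rm ran}(\varepsilon)^3 .$$
Consequently,
$$N_{\rm det}(\varepsilon)\le C\rho^4\ln\rho\cdot N_{\rm ran}(\varepsilon/128)^3 .$$

By Theorem 1, the exponent 3 is optimal in both places. The first inequality is a variant of the upper bound in [4]. We prove it because we need a form with no logarithm of $\operatorname{sfat}$. The other inequalities are new.

**Theorem 3 (every modulus).** Let $\omega$ be a modulus, $T\ge1$ and $0<\gamma\le D/2$.

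(a) If $\operatorname{fat}(\gamma)>T$ or $\operatorname{sfat}(\gamma)\ge CT^2\ln(D/\gamma)$, then $R^{\rm det}_\omega(T)\ge cT\omega(\gamma/T)$.

(b) If $\operatorname{sfat}(\gamma)\ge CT^3(D/\gamma)^2$, then $R^{\rm ran}_\omega(T)\ge cT\omega(\gamma/T)$.

(c) If $\operatorname{sfat}$ is finite at every scale, both minimax errors are $o(T\omega(1/T))$ as $T\to\infty$. Otherwise both are $\Theta(T\omega(1/T))$, with constants depending only on $K$ and the norm.

**Corollary 4.**

(a) On the unit ball of a Banach space, for any modulus, the rate $o(T\omega(1/T))$ is attainable if and only if the space is superreflexive.

(b) Some Banach space has a unit ball with $\operatorname{fat}(\gamma)=O(\gamma^{-2})$ and $N_{\rm ran}(\varepsilon)=\infty$ for all small $\varepsilon$.

(c) On the unit ball of $\ell_\infty^d$, we have $cT\omega(1/T)\le R^{\rm det}_\omega(T)\le CT\omega(1/T)$ for $1\le T<d$. In particular, for Hölder gradients, Frank–Wolfe is optimal among deterministic methods up to an absolute constant.

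### Method

To cover every modulus, we follow [1] and analyze a method through the curvature of the objective at one chosen scale, without first placing the objective in a parametric class.

For lower bounds, (1) lets a function built at a single scale serve for every modulus. For the randomized upper bound, the single number $\omega(r)$ controls the bias, the sampling noise and the curvature of a smoothed objective. That curvature, along a step $h$, is at most a multiple of $\|h\|_2\|h\|_\infty$. Replacing this product by the usual $\|h\|_2^2$ would give $n^{1/2}$ in place of $n^{1/3}$.

## 2. Curvature

**Lemma 5.** Let $f\in\mathcal F_\omega$, $g\in\partial f(x)$, $g'\in\partial f(y)$ and $\|x-y\|\le t$. Then
$$f(y)\le f(x)+\langle g,y-x\rangle+\omega(t),\qquad \|g-g'\|_*\le4\omega(t)/t.\tag{2}$$
If $F$ is convex, 1-Lipschitz and has a $(4/\delta)$-Lipschitz gradient, then $\frac{\omega(\delta)}{2\delta}F\in\mathcal F_\omega$.

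*Proof.* Subtract an affine function so that $g=0$ and $f\ge f(x)=0$. Write $x=\alpha y+(1-\alpha)w$. The definition of $\mu_f$ gives $f(y)\le(1-\alpha)\,\omega(t/(1-\alpha))$, which is at most $\omega(t)/(1-\alpha)$ by (1). Let $\alpha\to0$.

Next, for $\|h\|=t$, we have $\langle g',h\rangle\le f(y+h)\le\omega(2t)\le4\omega(t)$.

Finally, $\mu_F(t)\le\min(2t,2t^2/\delta)$, and (1) gives $\omega(\delta)\min(t/\delta,t^2/\delta^2)\le\omega(t)$. ∎

## 3. Lower bounds

### 3.1 A smooth maximum that ignores a decaying tail

The usual softmax depends on all its arguments, so it leaks information. The local smoothing in [9] avoids this at the price of a logarithm. We modify the entropy in the softmax instead.

Let $\kappa_i=\frac34\,7^{-|i|}$, a probability distribution on $\mathbb Z$, and let $H$ be Shannon entropy. For $v\in\mathbb R^q$, define
$$\Phi_q(v)=\max_w\ \{\langle w,v\rangle+H(\kappa*w)-H(\kappa)\},$$
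where $w$ ranges over probability vectors on $\{1,\dots,q\}$.

**Lemma 6.** The function $\Phi_B$ is convex and 1-Lipschitz in $\ell_\infty$. Its gradient is 4-Lipschitz from $\ell_\infty$ to $\ell_1$, and
$$\max_b v_b\le\Phi_B(v)\le\max_b v_b+\ln B.$$
If $k\le q\le B$ and $v_b\le v_k-2(b-k)$ for all $b>q$, then near $v$ the function $\Phi_B$ coincides with $\Phi_q$ applied to the first $q$ coordinates.

*Proof.* Convexity and the Lipschitz bound are immediate. The bounds on the value follow from $H(\kappa)\le H(\kappa*w)\le H(\kappa)+H(w)$.

We have $\|\kappa*h\|_1\ge(\frac34-\frac14)\|h\|_1$. By Pinsker's inequality, $-H(\kappa*w)$ is therefore $\frac14$-strongly convex in $\ell_1$. Its conjugate thus has a 4-Lipschitz gradient.

Put $\theta=\kappa*w$. Then $|\ln\theta_{i+1}-\ln\theta_i|\le\ln7$ for all $i$, and
$$\frac{\partial}{\partial w_b}H(\kappa*w)=-1-\sum_i\kappa_i\ln\theta_{b+i}.$$
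The series converges uniformly on the simplex, because $|\ln\theta_i|=O(|i|+B)$. Hence the partial derivatives in $w_b$ and $w_k$ differ by at most $|b-k|\ln7$.

Since $\ln7<2$, near $v$ the objective strictly increases when mass moves from any $b>q$ to $k$. So the maximizer is supported on $\{1,\dots,q\}$. ∎

Given $\gamma>0$ and $u_1,\dots,u_B\in\mathcal A$, set
$$\delta=\frac{\gamma}{14B},\qquad F_q(x)=\delta\,\Phi_q\big((u_b(x)/\delta-5b)_{b\le q}\big).$$
The function $F_B$ is convex and 1-Lipschitz, with a $(4/\delta)$-Lipschitz gradient. It has three further properties.

- **Locality.** If $k\le q$ and $u_b(x)-u_k(x)\le3\delta(b-k)$ for all $b>q$, then $F_B=F_q$ near $x$.
- **Gap.** Suppose $u_k(x)\ge-k\delta$ for some $k$, and $u_b(x^*)\le-\gamma$ for all $b$. Then $F_B(x)-F_B(x^*)\ge\gamma-6B\delta-\delta\ln B\ge\gamma/2$.
- **Transfer.** Suppose $T\le B\le6T$. An error lower bound $c\gamma$ on the functions $F_B$ gives the lower bound $7cB\,\omega(\delta)\ge c'T\omega(\gamma/T)$ on $\mathcal F_\omega$.

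The first two follow from Lemma 6. The third follows from Lemma 5 and (1).

### 3.2 Deterministic methods

Say that $K$ *resists for $B$ rounds with margin $\gamma$* if an adversary, shown arbitrary points $x_1,\dots,x_B\in E$ one at a time, can answer each $x_t$ with some $u_t\in\mathcal A$ so that:

- $u_t(x_t)\ge0$, and $u_b(x_t)\le u_t(x_t)$ for all $b>t$;
- at the end, some $x^*\in K$ has $u_b(x^*)\le-\gamma$ for all $b$.

**Lemma 7.** In this case, every deterministic method with $B-1$ queries has error at least $\gamma/2$ on some $F_B$.

*Proof.* Answer the query $x_t$ using $F_t$, and treat the output as $x_B$. Locality with $k=q=t$ shows that all answers are those of $F_B$. Apply Gap with $k=B$. ∎

If $\operatorname{fat}(\gamma)\ge B$, the classical adversary of [5] resists with margin $\gamma$. It takes the unused $a_j$ with largest $|a_j(x_t)|$ and chooses the sign that makes its value nonnegative. Trees need a different argument.

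**Lemma 8.** Let $\gamma\le D/2$. If $\operatorname{sfat}(\gamma)\ge CB^2\ln(D/\gamma)$, then $K$ resists for $B$ rounds with margin $\gamma/2$.

*Proof.* Translate so that $0\in K$. For a node $s$ of the shattered tree, let $K_s$ be the convex hull of the points $x_\sigma$ below $s$. The hulls of two siblings are at distance at least $2\gamma$. The adversary walks down the tree, starting at the root.

In round $t$, let $Y=\operatorname{span}(x_1,\dots,x_t)$. Take a $(\gamma/2)$-net of the ball of radius $2D$ in $Y$, with at most $(9D/\gamma)^t$ points. Call a net point *close* to $s$ if its distance from $K_s$ is less than $\gamma$.

No point is close to both children of $s$, so one step down can halve the number of close points. After at most $t\log_2(9D/\gamma)+1$ steps, none remain. Then $\operatorname{dist}(Y,K_s)\ge\gamma/2$, since points of norm greater than $2D$ are farther than $D$ from $K$.

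By Hahn–Banach, some norm-one linear functional $u_t$ vanishes on $Y$ and is at most $-\gamma/2$ on $K_s$. These answers satisfy both requirements, with $x^*$ any point of the last hull. The total depth used is at most $CB^2\ln(D/\gamma)$. ∎

### 3.3 Randomized methods

We average over blocks of random signs, in the spirit of Nemirovski's parallel lower bound [10].

**Lemma 9.** Let $T\ge1$, $\gamma\le D/2$ and $B=3(T+1)$. If $\operatorname{sfat}(\gamma)\ge CT^3(D/\gamma)^2$, then every randomized method with $T$ queries in $Q$ has error at least $3\gamma/7$ on some $F_B$.

*Proof.* Let $N=T+1$ and $m=\lceil90D^2/\delta^2\rceil$. Take a $\gamma$-shattered tree of depth $Bm$ and divide its levels into $B$ consecutive blocks of length $m$. For uniformly random $\sigma$, put
$$u_b=-\frac1m\sum_{j\in\text{block }b}\sigma_ja_j .$$
Then $u_b\in\mathcal A$ and $u_b(x_\sigma)\le-\gamma$. It suffices to bound the average error of a deterministic method. Let its queries be $x_1,\dots,x_T$ and its output $x_N$.

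Each $a_j$ vanishes somewhere in $K$, so $|a_j|\le3D$ on $Q$. If $x\in Q$ is determined by the blocks before $b$, Azuma's inequality gives, for integers $i\ge1$,
$$\Pr\big(|u_b(x)|>i\delta\ \big|\ \text{blocks before }b\big)\le2e^{-5i^2}\le64^{-i}.\tag{3}$$

*Measuring progress.* Set $p_0=0$. Let $i_t$ be the largest $i\ge1$ such that $p_{t-1}+i\le B$ and $|u_{p_{t-1}+i}(x_t)|>i\delta$. If there is none, let $i_t=0$. Put
$$k_t=p_{t-1}+i_t+1,\qquad p_t=p_{t-1}+2i_t+1 .$$
If $p_t<b=p_{t-1}+i\le B$, then $i\ge2i_t+2$, and so
$$u_b(x_t)-u_{k_t}(x_t)\le(i+i_t+1)\delta\le3(i-i_t-1)\delta=3\delta(b-k_t).$$
By Locality, the answer at $x_t$ is that of $F_{\min(p_t,B)}$.

*Progress is slow.* Fix a possible value of the whole sequence $(i_1,\dots,i_N)$, and hence of $(p_t)$. Run the method with its $t$-th answer taken from $F_{\min(p_t,B)}$, extending its rules arbitrarily to impossible transcripts. Call the resulting points $x_t'$. The point $x'_t$ depends only on the first $p_{t-1}$ blocks.

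If the fixed sequence actually occurs, then $x_t=x'_t$ for all $t$. Hence $|u_{p_{t-1}+i_t}(x_t')|>i_t\delta$ whenever $i_t>0$. The $t$-th of these events is determined by the first $p_{t-1}+i_t\le p_t$ blocks. Applying (3) to them successively shows that the fixed sequence has probability at most $64^{-\sum_t i_t}$.

Summing over all sequences gives
$$\mathbb E\,8^{\sum_t i_t}\le\Big(\sum_{i\ge0}8^{-i}\Big)^N=(8/7)^N .$$
By Markov's inequality, $\sum_ti_t<N$ with probability at least $6/7$. On that event, $k_N\le p_N\le3N=B$, and $u_{k_N}(x_N)\ge-(i_N+1)\delta\ge-k_N\delta$. By Gap, the error is then at least $\gamma/2$. ∎

Lemmas 7–9 and Transfer prove Theorem 3(a) and (b).

## 4. Upper bounds in every geometry

A *$\gamma$-separated tree* is a complete binary tree of points of $K$ in which each internal point is the midpoint of its two children, and siblings are at distance at least $2\gamma$. These are the trees of James [11]. Let $J(\gamma)$ be the supremum of their depths.

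**Lemma 10.** For $0<\gamma\le D/2$,
$$\operatorname{sfat}(\gamma)\le J(\gamma)\le C(D/\gamma)^2\ln(D/\gamma)\operatorname{sfat}(\gamma/8).$$

*Proof.* For the first inequality, label each node of a shattered tree by the average of the $x_\sigma$ below it.

For the second we use the experts construction from online learning [12, 13]. Let $\eta=\gamma/8$ and $S=\operatorname{sfat}(\eta)\ge1$, and assume $S<\infty$. Take a $\gamma$-separated tree of depth $n\ge S$. A uniformly random path gives a martingale with $M_j-M_{j-1}=\sigma_jd_j$, where $d_j$ is determined by the earlier signs and $\|d_j\|\ge\gamma$.

Let $g_j$ be a norming functional of $d_j$, and put $a_j(x)=\langle g_j,x-M_{j-1}\rangle$. Then $|a_j|\le D$ on $K$, and
$$\mathbb E\sum_j\sigma_ja_j(M_n)\ge\gamma n.$$

Divide $[-D,D]$ into $k=\lceil D/\eta\rceil$ consecutive bins of length $2\eta$, the last possibly shorter. Define the *rank* of $V\subset K$ as the largest depth of an $\eta$-shattered tree with all points in $V$. The empty set has rank $-1$. If $V\ne\emptyset$, two nonadjacent bins $I$ cannot both give sets $V\cap a_j^{-1}(I)$ of the same rank as $V$. Otherwise their trees could be joined into a deeper one.

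An *expert* is specified by at most $S$ rounds and one bin for each. It maintains a set $V$, initially $K$, and acts as follows.

- In a specified round $j$, it predicts a point of the specified bin $I$ and replaces $V$ by $V\cap a_j^{-1}(I)$.
- In any other round, it predicts a point of a bin $I$ that maximizes the rank of $V\cap a_j^{-1}(I)$.

There are at most $(ekn/S)^S$ experts. Each prediction depends only on the earlier signs.

For every $\sigma$, some expert predicts all the values $a_j(M_n)$ within $4\eta=\gamma/2$. To find it, specify exactly those rounds in which the bin containing $a_j(M_n)$ lowers the rank, together with that bin. There are at most $S$ such rounds, because $M_n$ stays in $V$. In all other rounds the predicted and true bins are equal or adjacent.

The sub-Gaussian maximal inequality, applied to the experts, now gives
$$\gamma n\le\gamma n/2+D\sqrt{2nS\ln(ekn/S)}.$$
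Thus $n/S\le8(D/\gamma)^2\ln(ekn/S)$, which implies the claim. ∎

Suppose $J(\gamma)<\infty$. Let $\tau(z)$ be the largest depth of a $\gamma$-separated tree in $K$ with root $z$. For a nonempty convex $V\subset K$, choose a *center* $z(V)$ that maximizes $\tau$ on $V$.

**Lemma 11.** Along a decreasing sequence of nonempty convex subsets of $K$, the center makes at most $J(\gamma)$ moves of length at least $2\gamma$.

*Proof.* Let $V'\subset V$ have centers $z'$ and $z$. Then $\tau(z')\le\tau(z)$. If $\|z-z'\|\ge2\gamma$, their midpoint lies in $V$ and is the root of a tree of depth $\tau(z')+1$. Hence $\tau(z')<\tau(z)$. ∎

**Lemma 12.**

(a) $N_{\rm det}(\varepsilon)\le J(\varepsilon/2)+1$.

(b) For all $\gamma>0$ and $T\ge1$, a deterministic method has error at most $8T\omega(2\gamma/T)$ on $\mathcal F_\omega$ using at most $C[\,T+(J(\gamma)+1)\ln(2+DT/\gamma)\,]$ queries, all in $K$.

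*Proof.* (a) Take $\gamma=\varepsilon/2$ and $V=K$. Query $z=z(V)$, receive $g$, and intersect $V$ with $\{x:\langle g,x-z\rangle\le-\varepsilon\}$. Repeat. While $V$ is nonempty, the center moves by at least $\varepsilon$ each time. So $V$ is empty after at most $J(\gamma)+1$ queries. By convexity, the best queried point then has error at most $\varepsilon$.

(b) We use an accelerated level method [14] that rejects long moves, as in [7]. Put $\varepsilon=8T\omega(2\gamma/T)$. Query one point of $K$ and nearly minimize its linearization over $K$. By (2), this gives $y\in K$ with error at most $\Delta=2\omega(D)$.

While $\Delta>\varepsilon$, run the following phase. Set
$$\ell=f(y)-\Delta/2,\qquad \alpha=\min\{1,\Delta/(\varepsilon T)\},\qquad V=K.$$
Since $\alpha T\ge1$, the scaling law gives $\omega(2\alpha\gamma)\le(\alpha T)^2\omega(2\gamma/T)\le\alpha\Delta/8$. Repeat these steps:

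1. With $z=z(V)$, query $x=(1-\alpha)y+\alpha z$. Let $l$ be the linearization of $f$ at $x$, and replace $V$ by $V\cap\{l\le\ell\}$.
2. If $V$ is empty, then $\inf_Kf\ge\ell$. End the phase with its starting point, whose error is at most $\Delta/2$.
3. Otherwise let $z'=z(V)$. If $\|z'-z\|<2\gamma$, replace $y$ by $y'=(1-\alpha)y+\alpha z'$.

By (2), each replacement satisfies
$$f(y')\le l(y')+\omega(2\alpha\gamma)\le(1-\alpha)f(y)+\alpha\ell+\alpha\Delta/8 .$$
End the phase after $\lceil1/\alpha\rceil$ replacements. At that point $f(y)-\ell\le\Delta/(2e)+\Delta/8<3\Delta/8$, so $f(y)$ has dropped by at least $\Delta/8$. However the phase ends, we may replace $\Delta$ by $7\Delta/8$.

By Lemma 11, a phase uses at most $J(\gamma)+3+T\varepsilon/\Delta$ queries. The terms $T\varepsilon/\Delta$ sum to at most $8T$. By (1), there are at most $C\ln(2+DT/\gamma)$ phases. ∎

### Proof of Theorem 2

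The first inequality follows from Lemmas 10 and 12(a).

For the other two, assume $\gamma=8\varepsilon\le D/2$, since otherwise they are trivial. Every method with error $\varepsilon<D/2$ needs at least one query, as one sees from the objectives $\pm g$ with $g$ nearly norming a diameter of $K$. Lemmas 7 and 8 force error $\gamma/4>\varepsilon$, which gives the second inequality.

For the third, we must remove the restriction to $Q$ from Lemma 9. Given a convex 1-Lipschitz $f$, put
$$\bar f(x)=\tfrac13\max\{f(x),\ f(o)+3\|x-o\|-4D\}.$$
This function is convex and 1-Lipschitz, and equals $f/3$ on $K$. Outside $Q$ the second term is strictly larger. So a method with $T$ unrestricted queries and error $\varepsilon$, run on $\bar f$, yields a method for $f$ with $T+1$ queries in $Q$ and error $3\varepsilon$. Since $3\varepsilon<3\gamma/7$, Lemma 9 gives the third inequality. ∎

### Proofs of Theorem 3(c) and Corollary 4

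By (1), changing $T$ by a constant factor changes $T\omega(1/T)$ by at most that factor. Since $J(D)=0$, Lemma 12(b) gives error at most $CT\omega(D/T)$ with $T$ queries, in every geometry. For $T$ below an absolute constant, the initial query suffices. If some $\operatorname{sfat}(\gamma)$ is infinite, Theorem 3(a) and (b) give matching lower bounds.

Otherwise every $J(\gamma)$ is finite, by Lemma 10. Fix $\gamma\le1/2$. For all large $T$, Lemma 12(b) and (1) give error at most $C\gamma\,T\omega(1/T)$ with $T$ queries. Since $\gamma$ is arbitrary, Theorem 3(c) follows.

James [11] proved that a Banach space is superreflexive if and only if its unit ball has $J(\gamma)<\infty$ for all $\gamma>0$. With Lemma 10, this gives Corollary 4(a).

James [15] also constructed a nonreflexive Banach space $Z$ of type 2. Take $E=Z^*$. By local reflexivity, $E^*$ has type 2. If $m$ affine functions with linear parts $g_j$ are $\gamma$-shattered, then
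$$\gamma m\le\mathbb E\Big\|\sum_j\sigma_jg_j\Big\|_*=O(\sqrt m).$$
So $\operatorname{fat}(\gamma)=O(\gamma^{-2})$. But $E$ is not reflexive, so some $\operatorname{sfat}(\gamma)$ is infinite. Theorem 2 gives Corollary 4(b).

On the cube, $\operatorname{fat}(1)\ge d$. Theorem 3(a) and the upper bound above give Corollary 4(c). ∎

## 5. The flow polytope: proof of Theorem 1

### 5.1 The dimensions

For all $g_1,\dots,g_m$ with $\|g_i\|_1\le1$, and independent uniform signs $\sigma_i$,
$$\mathbb E\sup_{x\in P_n}\Big|\sum_i\sigma_i\langle g_i,x\rangle\Big|\le4\sqrt m.\tag{4}$$
By convexity and symmetry, it suffices to prove this when $g_i=e_{v_i}$ are coordinate functionals and $x$ ranges over path indicators. Order the leaves from left to right. The leaves below $v_i$ form an interval $[l_i,r_i]$. For the path to leaf $\lambda$, the sum equals
$$\sum_i\sigma_i\mathbf 1[l_i\le\lambda]-\sum_i\sigma_i\mathbf 1[r_i<\lambda].$$
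Each term is a partial sum of the signs in a fixed order. Doob's inequality bounds the expected maximum of its absolute value by $2\sqrt m$. This proves (4).

A $\gamma$-shattered set of size $m$ therefore has $\gamma m\le4\sqrt m$, so $\operatorname{fat}(\gamma)\le16/\gamma^2$.

Choosing two children $v,v'$ of each node and using the function $(x_v-x_{v'})/2$ shows that $\operatorname{sfat}(1/2)\ge n$. On $P_n$ we have $\|x\|_2^2\le n$. A random path in a $\gamma$-separated tree is a martingale with orthogonal increments of Euclidean length at least $\gamma$. Hence $J(\gamma)\le n/\gamma^2$.

This proves part (a). Lemma 12(a) gives $N_{\rm det}(\varepsilon)\le4n/\varepsilon^2+1$. Theorem 2 at accuracy $1/20$ gives $N_{\rm ran}(\varepsilon)\ge cn^{1/3}$.

### 5.2 The deterministic lower bound

We show that $P_n$ resists for any $B\le n$ rounds with margin $1/5$. In round $t$, the adversary is at a node of depth $t-1$. For each child $v$ of that node, put
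$$y_v=(x_1(v),\dots,x_t(v))\in\mathbb R^t.$$
Let $W$ be the convex hull of the vectors $\pm y_v$. The $5^n+1$ sets $y_v+\frac14W$ all lie in $\frac54W$. By volume comparison in the span of $W$, two of them intersect. So there are children $v\ne v'$ with
$$y_v-y_{v'}=\sum_w\lambda_wy_w,\qquad\|\lambda\|_1\le\tfrac12,$$
where $w$ ranges over the children.

The adversary answers
$$u_t=\tfrac25\Big(e_{v'}-e_v+\sum_w\lambda_we_w\Big)$$
and moves to $v$. This functional has norm at most 1 and vanishes at $x_1,\dots,x_t$. It is at most $-1/5$ on every path through $v$.

Lemma 7 now gives error at least $1/10$ for every $T<n$, so $N_{\rm det}(\varepsilon)\ge n$. Transfer gives the first claim of part (c).

### 5.3 The randomized method

We use accelerated randomized smoothing, due to Duchi, Bartlett and Wainwright [16], with a sharper curvature estimate.

Let $f\in\mathcal F_\omega$. Let $\xi$ have independent coordinates with density $\cos^2(\pi s/2)$ on $[-1,1]$, and define $\tilde f(x)=\mathbb Ef(x+r\xi)$. Since $\mathbb E\xi=0$, Jensen's inequality and (2) give
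$$f\le\tilde f\le f+\omega(r).\tag{5}$$
The function $f$ is differentiable almost everywhere, and $\nabla\tilde f(x)=\mathbb E\nabla f(x+r\xi)$.

**Curvature.** The joint density $p$ of $\xi$ is $C^1$ with compact support. The coordinates $-\pi\tan(\pi\xi_v/2)$ of $\nabla\ln p(\xi)$ are independent, with mean zero and variance $\pi^2$. By Cauchy–Schwarz,
$$\int|\langle\nabla p,h\rangle|\le\pi\|h\|_2.$$
Since $\int\nabla p=0$, for any $g\in\partial f(x)$ we have
$$\nabla^2\tilde f(x)h=-\frac1r\int\big(\nabla f(x+r\xi)-g\big)\,\langle\nabla p(\xi),h\rangle\,d\xi .$$
By (2), this vector has $\ell_1$ norm at most $4\pi\omega(r)\|h\|_2/r^2$. With $\Lambda=2\pi\omega(r)/r^2$, we obtain
$$\tilde f(x+h)\le\tilde f(x)+\langle\nabla\tilde f(x),h\rangle+\Lambda\|h\|_2\|h\|_\infty.\tag{6}$$

**Sampling.** Let $\hat g$ be the average of the gradients at $m=\lceil r^{-2}\rceil$ independent points $x+r\xi$. By (2), each sample is within $4\omega(r)/r$ of $g$ in $\ell_1$. Symmetrization and (4) give
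$$\mathbb E\sup_{z,z'\in P_n}\langle\nabla\tilde f(x)-\hat g,\,z-z'\rangle\le2\cdot2\cdot\frac{4\omega(r)}r\cdot\frac4{\sqrt m}\le64\,\omega(r).\tag{7}$$
The sample size does not depend on $n$.

**The method.** Set $k=\lceil n^{1/3}r^{-4/3}\rceil$ and $\beta=\Lambda\sqrt{2k/n}$. Choose $y_0=z_0\in P_n$. For $t=1,\dots,k$, put $\alpha_t=2/(t+1)$ and compute
$$\begin{aligned}
x_t&=(1-\alpha_t)y_{t-1}+\alpha_tz_{t-1},\\
z_t&=\arg\min_{z\in P_n}\Big\{t\langle\hat g_t,z\rangle+\tfrac\beta2\|z-z_{t-1}\|_2^2\Big\},\\
y_t&=(1-\alpha_t)y_{t-1}+\alpha_tz_t,
\end{aligned}$$
where $\hat g_t$ is a fresh estimate at $x_t$. Output $y_k$. The number of queries is $km\le4n^{1/3}r^{-10/3}$, and all queries are within distance $r$ of $P_n$.

**Analysis.** Let $x^*$ minimize $f$ on $P_n$. Put
$$A_t=\tfrac{t(t+1)}2,\qquad s_t=\|z_t-z_{t-1}\|_2,\qquad G_t=A_t\big(\tilde f(y_t)-\tilde f(x^*)\big).$$
We have $A_t\alpha_t=t$, $A_t(1-\alpha_t)=A_{t-1}$ and $A_t\alpha_t^2\le2$. Also $y_t-x_t=\alpha_t(z_t-z_{t-1})$ and $\|z_t-z_{t-1}\|_\infty\le1$. So (6) and convexity give
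$$G_t\le G_{t-1}+t\langle\nabla\tilde f(x_t),z_t-x^*\rangle+2\Lambda s_t .$$
The optimality condition for $z_t$ gives
$$t\langle\hat g_t,z_t-x^*\rangle\le\tfrac\beta2\big(\|z_{t-1}-x^*\|_2^2-\|z_t-x^*\|_2^2-s_t^2\big).$$
Now sum over $t$. Use (7), the bound $2\Lambda s-\beta s^2/2\le2\Lambda^2/\beta$, and $\|z_0-x^*\|_2^2\le2n$. This yields
$$\mathbb EG_k\le\beta n+\frac{2k\Lambda^2}\beta+64A_k\omega(r)=2\Lambda\sqrt{2kn}+64A_k\omega(r).$$
Divide by $A_k\ge k^2/2$, and apply (5) and $k^{3/2}\ge\sqrt n/r^2$:
$$\mathbb Ef(y_k)-f(x^*)\le(1+8\sqrt2\,\pi+64)\,\omega(r)\le101\,\omega(r).$$

This completes part (c). Taking $\omega(t)=2t$ and $r=\varepsilon/202$ completes part (b). ∎

**Remark (feasible queries).** The cubic gap persists when all queries must be feasible. Fix $\varepsilon\le1/20$, let $r=\varepsilon/203$, and take $K=P_n+\{h:\|h\|_\infty\le r\}$. The method above queries only in $K$ and has error at most $202r+r=\varepsilon$. The adversary of §5.2 allows arbitrary queries and outputs, so deterministic methods still need $n$ queries.

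## 6. What is not settled

The cubic law is sharp at fixed accuracy. I do not claim that the powers of $\varepsilon$ in Theorems 1 and 2 are optimal. Three questions remain:

- At fixed accuracy, deterministic complexity lies between $\operatorname{sfat}^{1/2}$ and $\operatorname{sfat}$, up to changes of scale. Can the exponent $1/2$ be raised?
- The polytope $P_n$ has dimension $e^{\Theta(n^2)}$. Is there a polynomial gap in dimension polynomial in $n$?
- Does randomization help for functions with Lipschitz gradients?
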